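\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb,times}

\theoremstyle{plain}
\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}{Theorem}
\numberwithin{equation}{section}

\newcommand{\R}{{\mathbb R}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\yy}{\mathbf{y}}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}

\begin{document}

\title[Barriers and the concentration of divisors]
{Random walks with barriers and the concentration of divisors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Delta(n)$ be the largest number of divisors of $n$ in an interval
$(e^u,e^{u+1}]$. We show that $\Delta(n)$ has mean value
$O((\log\log x)^{1.37})$ on $[1,x]$, and that
$\Delta(n)\le(\log\log n)^{0.37}$ for almost all $n$. Both exponents are
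within $0.017$ of best possible. We also find the order of magnitude of
every moment of order $t>1$.
\end{abstract}

\maketitle

%
\section{Introduction}
%

For a positive integer $n$, let $\tau(n)$ be the number of its divisors and let
$$
\Delta(n)=\max_{u\in\R}\ \#\{d\mid n:\ e^u<d\le e^{u+1}\}.
$$
This function was introduced by Erd\H os. In 1979, Hooley \cite{Ho} showed
that upper bounds for its mean value
$$
A(x)=\frac1x\sum_{n\le x}\Delta(n)
$$
have applications to Waring's problem and to Diophantine approximation,
and he proved that $A(x)\ll(\log x)^{4/\pi-1}$. Work of Hall and Tenenbaum
(see \cite{HT}) gave $\log\log x\ll A(x)\le(\log x)^{o(1)}$. In 2023,
Koukoulopoulos and Tao \cite{KT} proved that $A(x)\ll(\log\log x)^{11/4}$,
and La Bret\`eche and Tenenbaum \cite{BT3} refined their method to get
\be\label{oldmean}
A(x)\ll(\log\log x)^{5/2}.
\ee
In the other direction, Ford, Koukoulopoulos and Tao \cite{FKT} showed that
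\be\label{lowmean}
A(x)\ge(\log\log x)^{1+\eta-o(1)},\qquad \eta=0.35332\ldots.
\ee

The typical size of $\Delta(n)$ has been studied for as long. Maier and
Tenenbaum \cite{MT1} settled a conjecture of Erd\H os by showing that
$\Delta(n)>1$ for almost all $n$, and they later \cite{MT2} placed
$\Delta(n)$ between the powers $0.33827\ldots$ and $\log 2$ of $\log\log n$.
The best bounds known to us are
\be\label{oldnormal}
(\log\log n)^{\eta-o(1)}\le\Delta(n)\le(\log\log n)^{0.6102\ldots+o(1)}
\qquad(\text{almost all }n).
\ee
The upper bound is due to La Bret\`eche and Tenenbaum \cite{BT2}. The lower
bound is due to Ford, Green and Koukoulopoulos \cite{FGK}, who conjectured
that it is sharp.

We shall prove upper bounds that nearly match the lower bounds in
\eqref{lowmean} and \eqref{oldnormal}. We first describe the random walk on
which the proofs are based.

%
\section{Divisors and barriers}\label{sec:model}
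%

For a random integer, the numbers of prime factors $p$ with
$j<\log\log p\le j+1$ behave like independent Poisson variables of mean 1.
So let $X_0,X_1,\ldots$ be such variables, and put
$$
S_0=0,\qquad S_j=X_0+\cdots+X_{j-1},\qquad M_j=2^{S_j}e^{-j}.
$$
Then $S_j-j$ is Kolmogorov's random walk, the second example in
\cite[\S2]{F2}. For $t>0$,
\be\label{Mt}
\EE M_j^t=e^{\gamma(t)j},\qquad \gamma(t)=2^t-t-1.
\ee
The exponent $\gamma(t)$ is negative for $t<1$, zero for $t=1$ and positive
for $t>1$.

Next we place the primes. Let $\phi(w)=\max(0,1-|w|)$. Let
$\xi_1,\xi_2,\ldots$ be independent of each other and of the walk, with
$\log\xi_i$ having density $\phi$. Each $\xi_i$ then has a density that is
bounded and Lipschitz on $\R$. Define
$$
b_i=e^j,\qquad a_i=b_i\xi_i\qquad(S_j<i\le S_{j+1}),
$$
and write $a_I=\sum_{i\in I}a_i$ and $[N]=\{1,\ldots,N\}$. The $a_i$ play
the part of the numbers $\log p$, and the analogue of $\Delta$ is
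$$
D_T=\max_{u\in\R}\ \#\{I\subseteq[S_T]:\ u\le a_I\le u+1\},
$$
where $T$ is an integer close to $\log\log x$. The points $\log a_i$ with
$i\le S_T$ form a Poisson process of intensity $\sum_{0\le j<T}\phi(w-j)$.
This intensity is at most 1, vanishes outside $[-1,T]$, and equals 1 on
$[0,T-1]$.

The rest of this section is motivation and is not used in the proofs.
The quantity $M_j$ measures the number of sums $a_I$ per unit length at time
$j$. Ford \cite{F1} found that integers with a divisor in a prescribed interval
$(y,2y]$ come mainly from walks that stay below the barrier
$j/\log2+O(1)$ and end close to it. This was one motivation for the barrier
estimates of \cite{F2}. Green and Sawhney \cite{GS} have developed the idea into
an asymptotic formula for the corresponding problem about permutations, and
Ford, Gabdullin and Pratt \cite{FGP} have counted integers with many divisors
in $(y,2y]$.

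In the definition of $D_T$ the interval is not prescribed, and two effects
appear. First, the walk may pass far above the barrier $j/\log 2$. The
martingale $M_j$ reaches the level $\lambda$ with probability about
$1/\lambda$, for $\lambda$ up to $e^{cT}$, and this contributes a factor $T$
to $\EE D_T$. Second, below the barrier $(1+\eps)j$ the sums $a_I$ are sparse,
but about $T^\eta$ of them can still be made to coincide. The bound
\eqref{lowmean} is the product of these two effects. An upper bound must
control the second effect, and must show that no third one contributes.

%
\section{Statement of the main results}
%

We write $f\ll g$ or $f=O(g)$ if $|f|\le cg$ for a constant $c$, and
$f\asymp g$ if $f\ll g\ll f$. Implied constants may depend on the fixed
parameters $t$, $\eps$ and $q$, and on nothing else. ``Almost all'' refers to
natural density.

\begin{thm}\label{mean}
For $x\ge16$,
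$$
\sum_{n\le x}\Delta(n)\ll x(\log\log x)^{1.37}.
$$
\end{thm}

\begin{thm}\label{normal}
For almost all $n$, we have $\Delta(n)\le(\log\log n)^{0.37}$.
\end{thm}

\begin{thm}\label{moments}
For every fixed real $t>1$ and all $x\ge16$,
$$
\sum_{n\le x}\Delta(n)^t\asymp x(\log x)^{2^t-t-1}.
$$
\end{thm}

By \eqref{lowmean} and \eqref{oldnormal}, the exponents in Theorems
\ref{mean} and \ref{normal} cannot be taken below $1.3533$ and $0.3533$.
We do not determine the exact exponents, and the conjecture of \cite{FGK} is
left open. In Theorem \ref{moments} the power of $\log x$ was known (see
\cite{HT}), and the point is that no unbounded factor is lost. The substance
lies in the range $1<t\le2$, since Hooley's Fourier method suffices for $t>2$.

One conflict must be pointed out. As we recall it, \cite{BT3} also asserts that
$A(x)\gg(\log\log x)^{3/2}$. That assertion and Theorem \ref{mean} cannot both
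hold. We have not been able to re-examine its proof, so we cannot say where the
disagreement arises. Our proofs quote no earlier result about $\Delta$, and the
upper bounds use no arithmetic beyond the prime number theorem, so they can be
checked independently.

The proof of \eqref{oldmean} bounds a maximum by an $L^q$ norm with $q$ as
large as $\log\log x$, and this loses a power of $\log\log x$. We use instead a
decomposition into dilates of a test function of integral zero. Each of the $T$
pieces is a product of $M_s$ and an independent oscillating sum, and high
excursions of the walk have little influence on that sum. The oscillating sum
is then bounded by counting coincidences among the $a_I$ while the walk is
below a barrier.

Several ingredients come from earlier work. Recursions for $L^q$ norms, taken
one prime at a time, go back to Maier and Tenenbaum and are central in
\cite{HT} and \cite{KT}. The cancellation in Lemma \ref{square} parallels that
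found by La Bret\`eche and Tenenbaum \cite{BT1} for divisors weighted by a
character. Counting families of subsets modulo their common elements is taken
from \cite{MT1} and \cite{FGK}, and the fractional powers in
\S\ref{sec:recursion} were suggested by the optimization problem solved in
\cite{FGK}.

Section \ref{sec:transfer} passes from integers to the walk. Section
\ref{sec:rough} contains the decomposition and a mean square bound, and
\S\ref{sec:recursion} bounds the number of coincidences. The three theorems
are deduced in \S\ref{sec:proofs}.

%
\section{Reduction to the random walk}\label{sec:transfer}
%

For a finite set $\Pi\subset\R$, let $D(\Pi)$ be the largest number of subsets
$I\subseteq\Pi$ whose sums $\sum_{w\in I}e^w$ lie in one closed interval of
length 1. Adding a point to $\Pi$ does not decrease $D(\Pi)$, and at most
doubles it.

\begin{lem}\label{transfer}
Let $t>0$, $x\ge16$ and $T=\lceil\log\log x\rceil+C_0$, where $C_0$ is a large
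absolute integer constant. Then
$$
\sum_{n\le x}\Delta(n)^t\ll x\,\EE D_T^t.
$$
\end{lem}

\begin{proof}
The first step is standard. Every divisor of $km$ is a divisor of $k$ times a
divisor of $m$, so $\Delta(km)\le\tau(k)\Delta(m)$. By Chebyshev's bound,
$$
\sum_{n\le x}\Delta(n)^t\log n
\le\sum_{m\le x}\Delta(m)^t\sum_{p^\nu\le x/m}(\nu+1)^t\log p
\ll x\sum_{m\le x}\frac{\Delta(m)^t}{m}.
$$
Since $\log x\le\log n+x/n$, we may replace $\log n$ by $\log x$ on the left.
Write $m$ as a square times a squarefree number, and use
$\sum_k\tau(k^2)^t/k^2\ll1$ and $\prod_{p\le x}(1+1/p)\asymp\log x$. This gives
$$
\sum_{n\le x}\Delta(n)^t\ll x\,\EE\Delta(\mathbf n)^t,
$$
where the random squarefree integer $\mathbf n$ contains each prime $p\le x$
independently with probability $1/(p+1)$.

Put $\lambda(v)=\sum_{p\le v}\log(1+1/p)$. The intervals
$H_p=(\lambda(p-1),\lambda(p)]$ with $p\le x$ partition $(0,\lambda(x)]$, and
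$\lambda(x)\le T-1$ if $C_0$ is large. Let $\Pi$ be the set of points
$\log a_i$, $i\le S_T$, that lie in $(0,\lambda(x)]$. It is a Poisson process of
intensity 1 there, so we may take $\mathbf n$ to be the product of the primes
$p$ for which $H_p$ meets $\Pi$.

The prime number theorem with its classical error term gives
$e^{\lambda(p)}=c_1\log p+O(1/\log p)$ for a constant $c_1>0$. Hence
$$
e^w=c_1\log p+O(e^{-w})\qquad(w\in H_p).
$$
Choose one point of $\Pi\cap H_p$ for each $p\mid\mathbf n$. Distinct divisors
$d$ of $\mathbf n$ then give distinct subsets of $\Pi$, with sums
$c_1\log d+O(R)$, where $R=\sum_{w\in\Pi}e^{-w}$. Therefore
$$
\Delta(\mathbf n)^t\ll(1+R)^tD(\Pi)^t\ll e^RD(\Pi)^t.
$$
Weighting the law of $\Pi$ by $e^R/\EE e^R$ produces a Poisson process of
intensity $\exp(e^{-w})$ on $(0,\lambda(x)]$. This has the law of
$\Pi\cup\Pi'$, where $\Pi'$ is an independent Poisson process of intensity
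$\exp(e^{-w})-1$. The latter intensity has total mass $\log\EE e^R=O(1)$. Thus
$$
\EE\bigl[e^RD(\Pi)^t\bigr]\ll\EE D(\Pi\cup\Pi')^t
\le\EE\,2^{t|\Pi'|}\cdot\EE D(\Pi)^t\ll\EE D_T^t. \qedhere
$$
\end{proof}

%
\section{Rough estimates}\label{sec:rough}
%

Let $\psi(u)=\phi(u)-e^{-1}\phi(u/e)$. This function is supported in $[-3,3]$,
is bounded by 1, has Lipschitz constant at most 2, and satisfies $\int\psi=0$.
Define
$$
g_i(u)=\sum_{I\subseteq[i]}\psi(u-a_I),\qquad G_L=\sup_u|g_{S_L}(u)|.
$$

\begin{lem}\label{decomp}
We have
$$
D_T\le2M_T+2\sum_{s=0}^{T-1}M_sG^{(s)},
$$
where each $G^{(s)}$ is independent of $M_s$ and has the law of $G_{T-s}$.
\end{lem}

\begin{proof}
Since $\phi\ge\frac12$ on $[-\frac12,\frac12]$, we have
$D_T\le2\sup_u\sum_{I\subseteq[S_T]}\phi(u-a_I)$. Insert the telescoping
identity
$$
\phi(u)=e^{-T}\phi(u/e^T)+\sum_{s=0}^{T-1}e^{-s}\psi(u/e^s).
$$
The first term contributes at most $M_T$ to the sum over $I$. In the term with
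index $s$, fix $I\cap[S_s]$, for which there are $2^{S_s}$ choices. This term
then contributes at most $M_sG^{(s)}$, where
$$
G^{(s)}=\sup_u\Bigl|\sum_{J\subseteq[S_T]\setminus[S_s]}\psi(u-e^{-s}a_J)\Bigr|.
$$
Given $X_0,\ldots,X_{s-1}$, the sequence $(e^{-s}a_i)_{S_s<i\le S_T}$ has the
law of $(a_i)_{i\le S_{T-s}}$, and the lemma follows.
\end{proof}

By \eqref{Mt}, $\EE M_L^2=e^L$. The next lemma shows that the condition
$\int\psi=0$ removes this exponential growth.

\begin{lem}\label{square}
For every $\eps>0$ and all $L\ge0$, we have $\EE G_L^2\ll e^{\eps L}$.
\end{lem}

\begin{proof}
First condition on the walk, so that $N=S_L$ and the $b_i\ge1$ are constants.
Put
$$
\alpha=\max\Bigl(1,\max_{i\le N}2^i/b_i\Bigr),\qquad
\beta=\max\Bigl(1,\max_{i\le N}2^i/b_i^2\Bigr),
$$
so that $\beta\le\alpha$. We claim that
\be\label{conditional}
\EE\|g_N\|_\infty^2\ll e^{\eps N}\alpha\beta.
\ee
This is trivial if $N=0$, so let $N\ge1$. Fix an even integer $q\ge4$. Set
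$m_j(i)=2^{-i}\int|g_i|^j$, and note that $m_1(i)\ll1$. Let $\EE_i$ denote
expectation over $a_i$ with $a_1,\ldots,a_{i-1}$ fixed.

The density of $a_i$ is $O(1/b_i)$ and has Lipschitz constant $O(1/b_i^2)$. As
$\psi$ has compact support and integral zero,
$\EE_i\psi(u\pm a_i)\ll b_i^{-2}$ uniformly in $u$. Consequently
\be\label{onestep}
\EE_i\,g_{i-1}(u\pm a_i)\ll\beta,\qquad
\EE_i|g_{i-1}(u-a_i)|^j\ll\alpha\,m_j(i-1).
\ee
Now $g_i(u)=g_{i-1}(u)+g_{i-1}(u-a_i)$. Expand its second and $q$-th powers and
integrate over $u$. For the cross terms in which one factor has exponent 1, use
the first bound in \eqref{onestep}, after translating $u$ by $a_i$ if necessary.
For the other cross terms use the second bound. Writing $m_j$ for $m_j(i-1)$, we
get
\begin{align}
\EE_i\,m_2(i)&\le m_2+O(\beta),\label{m2}\\
\EE_i\,m_q(i)&\le m_q+O\Bigl(\beta m_{q-1}
+\alpha\sum_{j=2}^{q-2}m_jm_{q-j}\Bigr).\label{mq}
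\end{align}

Define
$$
\kappa=N^q\alpha,\qquad V_i=\bigl(\kappa^{1-q/2}m_q(i)\bigr)^{2/q},\qquad
Y_i=N\beta+m_2(i)+V_i.
$$
The inequality
\be\label{interp}
m_j(i)\le\kappa^{-1}(\kappa Y_i)^{j/2}
\ee
holds for $j=2$ and $j=q$ by definition, and hence for $2\le j\le q$ by
H\"older's inequality. Moreover $\kappa Y_{i-1}\ge N^q\beta^2$ and
$\alpha/\kappa=N^{-q}$. So the error term in \eqref{mq} is
$O(N^{-q/2}\kappa^{-1}(\kappa Y_{i-1})^{q/2})$, which means that
$$
\EE_iV_i^{q/2}\le V_{i-1}^{q/2}+O\bigl((Y_{i-1}/N)^{q/2}\bigr).
$$
The function $v\mapsto v^{2/q}$ is concave and subadditive, so
$\EE_iV_i\le V_{i-1}+O(Y_{i-1}/N)$. Together with \eqref{m2}, this gives
$\EE_iY_i\le(1+O(1/N))Y_{i-1}$. Therefore $\EE Y_N\ll Y_0\ll N\beta$.

The function $g_N$ has Lipschitz constant at most $2^{N+1}$. Hence
$|g_N|\ge\frac12\|g_N\|_\infty$ on an interval of length
$2^{-N-1}\|g_N\|_\infty$, and by \eqref{interp},
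$$
\|g_N\|_\infty^{q+1}\ll2^N\int|g_N|^q\le4^N(\kappa Y_N)^{q/2}.
$$
As $\kappa Y_N\ge1$, it follows that
$\|g_N\|_\infty^2\ll16^{N/q}\kappa Y_N$. The right side has mean
$O(16^{N/q}N^{q+1}\alpha\beta)$. Taking $q$ large in terms of $\eps$ proves
\eqref{conditional}.

Now average over the walk. We have
$$
\alpha\beta\ll\sum_{0\le j,k\le L}2^{S_j+S_k}e^{-j-2k}.
$$
Since $\EE v^{X_0}=e^{v-1}$,
$$
\EE\bigl[e^{\eps S_L}2^{S_j+S_k}\bigr]
\le\exp\bigl\{3\min(j,k)+|j-k|+4(e^\eps-1)L\bigr\}.
$$
Also $3\min(j,k)+|j-k|=j+k+\min(j,k)\le j+2k$. Thus
$\EE G_L^2\ll(L+1)^2e^{4(e^\eps-1)L}$, which proves the lemma because $\eps$
is arbitrary.
\end{proof}

%
\section{Recursion formulas for clusters}\label{sec:recursion}
%

Lemma \ref{square} loses a small power of $e^L$, which is affordable when
$L=O(\log T)$. We now bound what the later part of the walk can add.

Fix integers $0\le L\le T$ and put $N=S_T$. A nonempty family of subsets of
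$[N]$ is \emph{admissible} if
\begin{enumerate}
\item $|a_I-a_{I'}|\le6$ for any two members $I,I'$, and
\item the sets $I\setminus[S_L]$, as $I$ runs over the family, are distinct.
\end{enumerate}
Let $K_L$ be the largest size of an admissible family. Note that $K_T=1$.

\begin{lem}\label{product}
We have $G_T\le K_LG_L$.
\end{lem}

\begin{proof}
Write $g_N(u)=\sum_Jg_{S_L}(u-a_J)$, where $J$ runs over the subsets of
$[N]\setminus[S_L]$. For each nonzero term, choose $I\subseteq[S_L]$ with
$|u-a_J-a_I|\le3$. The resulting sets $I\cup J$ form an admissible family, so
there are at most $K_L$ nonzero terms.
\end{proof}

A \emph{cluster} is an admissible family whose members have empty intersection.
Deleting the common elements from an admissible family gives a cluster of the
same size. The \emph{support} $U(\cC)$ of a cluster $\cC$ is the union of its
members, and its \emph{root} $r(\cC)$ is the largest element of $U(\cC)$. The
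only cluster of size 1 is $\{\emptyset\}$, to which we assign the root 0. By
(2), every other cluster has root greater than $S_L$.

Set
$$
y=0.859,\qquad B=1+2y=2.718<e,\qquad z=2y/B=0.6320\ldots.
$$
Let $k\ge2$ and $S_L<i\le N$. For a vector $\yy=(y_h)_{1\le h<i}$ with
$0\le y_h\le y$, define the sum over clusters
$$
Z_{k,i}(\yy)=\sum_{\substack{|\cC|=k\\ r(\cC)=i}}\
\prod_{\substack{h\in U(\cC)\\ h<i}}y_h.
$$
Give an ordered pair of clusters, not necessarily distinct, the weight
$$
w(\cP,\cQ)=z^{|U(\cP)\cup U(\cQ)|}\,2^{-|U(\cP)\cap U(\cQ)|}.
$$
Let $W_k$ be the sum of $w(\cP,\cQ)$ over all pairs with $|\cP|+|\cQ|=k$. Let
$W_{k,i}\le W_k$ be the part of this sum in which both roots are less than $i$.
Given the walk, $W_{k,i}$ depends only on $a_1,\ldots,a_{i-1}$.

\begin{lem}\label{recur}
Condition on the walk and fix $\yy$. Then, with an absolute implied constant,
$$
\EE\bigl[Z_{k,i}(\yy)\mid a_1,\ldots,a_{i-1}\bigr]
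\ll\frac{W_{k,i}}{b_i}\prod_{h<i}(1+2y_h).
$$
\end{lem}

\begin{proof}
Let $\cC$ be a cluster of size $k$ with root $i$. The families
$$
\{I\in\cC:\ i\notin I\}\qquad\text{and}\qquad
\{I\setminus\{i\}:\ I\in\cC,\ i\in I\}
$$
are nonempty and admissible. Let $J$ and $J'$ be their respective
intersections, and let $\cP$ and $\cQ$ be the clusters obtained by deleting
these. The quadruple $(\cP,\cQ,J,J')$ determines $\cC$. We have
$$
J\cap U(\cP)=J'\cap U(\cQ)=J\cap J'=\emptyset
$$
and $U(\cC)\setminus\{i\}=U(\cP)\cup U(\cQ)\cup J\cup J'$. By (1), a given
quadruple can arise only if $a_i$ lies in an interval of length 12 determined by
$a_1,\ldots,a_{i-1}$. This has probability $O(1/b_i)$.

Fix $\cP$ and $\cQ$, and sum the weight of $\cC$ over $J$ and $J'$. The sum is a
product over $h<i$, with the following factors.
\begin{itemize}
\item If $h$ is in neither support, it lies in $J$, in $J'$ or in neither.
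The factor is $1+2y_h$.
\item If $h$ is in exactly one support, there are two choices.
The factor is $2y_h\le z(1+2y_h)$.
\item If $h$ is in both supports, there is one choice.
The factor is $y_h\le\frac z2(1+2y_h)$.
\end{itemize}
The product is therefore at most $w(\cP,\cQ)\prod_{h<i}(1+2y_h)$. Now sum over
$\cP$ and $\cQ$.
\end{proof}

Below a barrier of slope close to 1, the factor $1/b_i$ outweighs the product in
Lemma \ref{recur}, because $B<e$. At the same time the weight $y$ has been
replaced by $z$, which is less than $y^3$. Iterating this gain shows that $W_k$
decays very rapidly with $k$.

\begin{thm}\label{clusters}
Let $\theta=0.369$. There are absolute constants $C,c>0$ such that, for $T$
sufficiently large and $C\log T\le L\le T$,
$$
\PP[K_L>2T^\theta]\ll e^{-cL}.
$$
\end{thm}

\begin{proof}
Put $\sigma=\theta/(1-\theta)=0.58478\ldots$. We need three numerical facts:
\begin{gather}
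\tfrac12<z<y^3=0.6338\ldots,\label{num1}\\
2z\Bigl(\frac{1+2^{2/3}}{B}\Bigr)^{3}\Bigl(\frac{1+2^{13/18}}{B}\Bigr)^{3.6}
<1.265\cdot0.863\cdot0.913<1,\label{num2}\\
3^{-\sigma}+3.6^{-\sigma}<0.5261+0.4729<1.\label{num3}
\end{gather}

We may assume that $L<T$. Fix $\rho\in(0,1)$ so small that
$c_0=1-(1+\rho)\log B$ is positive. By Chernoff's bound, the barrier condition
\be\label{barrier}
S_{j+1}\le(1+\rho)j\qquad(\text{all }j\ge L)
\ee
fails with probability $O(e^{-c'L})$ for some $c'>0$. Condition on a walk that
satisfies \eqref{barrier}. Put $\delta=e^{-c_0L/3}$ and $C=24/c_0$, so that
$\delta\le T^{-8}$. Then $N\le2T$. If $S_j<i\le S_{j+1}$ with $j\ge L$, then
$B^i/b_i\le e^{-c_0j}$, so
\be\label{bi}
B^i/b_i\le\delta^3\qquad(S_L<i\le N).
\ee

For each $i$ we use $i+1$ weight vectors. For $1\le\ell\le i$, the vector
$\yy^{(\ell)}$ has $y_h=2^{-1/3}$ for $h<\ell$ and $y_h=y$ for $\ell\le h<i$. The
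vector $\yy^*$ has $y_h=2^{-5/18}=0.8248\ldots$ for all $h<i$. All these entries
are at most $y$.

Let $K=\lceil T^\theta\rceil+1$, $v_1=1$, and $v_k=\delta^2W_k$ for $k\ge2$. By
Lemma \ref{recur} and Markov's inequality, applied conditionally on
$a_1,\ldots,a_{i-1}$, the probability that
$$
Z_{k,i}(\yy)>\frac{W_{k,i}}{\delta b_i}\prod_{h<i}(1+2y_h)
$$
is $O(\delta)$ for each $k$, $i$ and $\yy$. By \eqref{bi}, it follows that
outside an event of probability $O(T^3\delta)=O(\delta^{1/2})$ we have
\be\label{good}
Z_{k,i}(\yy)\le v_k\prod_{h<i}\frac{1+2y_h}{B}
\ee
simultaneously for $2\le k\le K$, $S_L<i\le N$ and all our vectors $\yy$. As
$K\le2T^\theta$, it suffices to deduce from \eqref{good} that there is no
cluster of size $K$. The rest of the argument is deterministic.

Let $2\le k\le K$. Consider the pairs in $W_k$ with given sizes $|\cP|=j$,
$|\cQ|=j'$ and given roots $r(\cP)=i\ge r(\cQ)=\ell$. We claim that their total
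weight is at most
\be\label{pairs}
v_j^3\,v_{j'}^{3.6}.
\ee
Suppose first that $j'\ge2$, so that also $j\ge2$. Let $u_h$ and $u_h'$ be the
indicators of $h\in U(\cP)$ and $h\in U(\cQ)$. The index $h$ contributes to
$w(\cP,\cQ)$ the factor $1$, $z$ or $z/2$, according as $u_h+u_h'$ is 0, 1 or 2.
By \eqref{num1}, this factor is at most each of
$$
2z\cdot2^{-u_h-u_h'},\qquad y^{3u_h},\qquad 1.
$$
Use the first bound for $h<\ell$, the second for $\ell\le h<i$ and the third for
$h\ge i$. Since $3.6\cdot\frac5{18}=1$, we obtain
$$
w(\cP,\cQ)\le(2z)^{\ell-1}
\Bigl(\prod_{\substack{h\in U(\cP)\\ h<i}}y_h^{(\ell)}\Bigr)^{3}
\Bigl(\prod_{\substack{h\in U(\cQ)\\ h<\ell}}y_h^*\Bigr)^{3.6}.
$$
Sum over $\cP$ and $\cQ$, using $\sum x_\nu^r\le(\sum x_\nu)^r$ for $r\ge1$ and
$x_\nu\ge0$. By \eqref{good}, the total weight is at most
\begin{multline*}
(2z)^{\ell-1}Z_{j,i}(\yy^{(\ell)})^3\,Z_{j',\ell}(\yy^*)^{3.6}\\
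\le v_j^3\,v_{j'}^{3.6}\biggl[2z\Bigl(\frac{1+2^{2/3}}{B}\Bigr)^{3}
\Bigl(\frac{1+2^{13/18}}{B}\Bigr)^{3.6}\biggr]^{\ell-1},
\end{multline*}
and \eqref{num2} gives the bound \eqref{pairs}. If $j'=1$ and $j\ge2$, then
$w(\cP,\cQ)\le y^{3|U(\cP)|}$, so the total weight is at most
$Z_{j,i}(\yy^{(1)})^3\le v_j^3$. If $j=1$, then $i=\ell=0$, so $j'=1$ and the
total weight is 1. This proves the claim.

The weight $w$ is symmetric, so summing \eqref{pairs} over sizes and roots gives
$$
W_k\le2k(N+1)^2\max_{j+j'=k}v_j^3\,v_{j'}^{3.6},
$$
where $j,j'\ge1$. For large $T$ we have $2K(N+1)^2\delta\le1$, and hence
\be\label{vrec}
v_k\le\delta\max_{j+j'=k}v_j^3\,v_{j'}^{3.6}\qquad(2\le k\le K).
\ee

By \eqref{num3}, there is a constant $\Lambda>0$ with
$\Lambda^{-\sigma}+3^{-\sigma}+3.6^{-\sigma}=1$. If $j+j'=k$, then
$k-1=1+(j-1)+(j'-1)$, and H\"older's inequality gives
$$
(k-1)^{1/\theta}\le\Lambda+3(j-1)^{1/\theta}+3.6\,(j'-1)^{1/\theta}.
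$$
Induction on $k$ in \eqref{vrec} now yields
$$
v_k\le\delta^{(k-1)^{1/\theta}/\Lambda}\qquad(1\le k\le K).
$$
If there were a cluster of size $K$, with root $i$ say, we would have
$$
y^{2T}\le Z_{K,i}(\yy^{(1)})\le v_K\le\delta^{T/\Lambda}.
$$
This is false for large $T$, since $\delta\le T^{-8}$.
\end{proof}

%
\section{Proof of Theorems \ref{mean}, \ref{normal} and \ref{moments}}
\label{sec:proofs}
%

Lemma \ref{square} and Theorem \ref{clusters} combine to give the key estimate.

\begin{lem}\label{key}
For $T\ge1$, we have $\EE G_T\ll T^{0.3695}$.
\end{lem}

\begin{proof}
As $G_T\le2^{S_T}$, we may assume that $T$ is large. Let $C$, $c$ and $\theta$
be as in Theorem \ref{clusters}, and put $L_0=\lceil C\log T\rceil$. Let $L^*$
be the least $L\in[L_0,T]$ with $K_L\le2T^\theta$; it exists because $K_T=1$.
Lemma \ref{product} gives $G_T\le2T^\theta G_{L^*}$. If $L^*=L>L_0$, then
$K_{L-1}>2T^\theta$. By the Cauchy--Schwarz inequality, Lemma \ref{square} and
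Theorem \ref{clusters},
\begin{align*}
\EE G_{L^*}&\le\EE G_{L_0}+\sum_{L_0<L\le T}
\bigl(\EE G_L^2\bigr)^{1/2}\,\PP[K_{L-1}>2T^\theta]^{1/2}\\
&\ll e^{\eps L_0/2}+\sum_{L>L_0}e^{(\eps-c)L/2}.
\end{align*}
The constants $C$ and $c$ do not depend on $\eps$. Choosing
$\eps<\min(c,0.001/C)$ makes the right side $O(T^{0.0005})$.
\end{proof}

From now on $T=\log\log x+O(1)$ is as in Lemma \ref{transfer}.

\begin{proof}[Proof of Theorem \ref{mean}]
By \eqref{Mt}, $\EE M_s=1$. Lemmas \ref{decomp} and \ref{key} give
$$
\EE D_T\le2+2\sum_{s=0}^{T-1}\EE G_{T-s}\ll T^{1.3695},
$$
and the theorem follows from Lemma \ref{transfer} with $t=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{normal}]
The square root is subadditive and concave, and $\gamma(\frac12)<0$. So the same
two lemmas give
$$
\EE D_T^{1/2}\ll1+\sum_{s=0}^{T-1}e^{\gamma(1/2)s}\,(\EE G_{T-s})^{1/2}
\ll T^{0.3695/2}.
$$
By Lemma \ref{transfer} with $t=\frac12$, the number of $n\in(\sqrt x,x]$ with
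$\Delta(n)>(\log\log n)^{0.37}$ is $O(xT^{-0.00025})=o(x)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{moments}]
The lower bound follows from the inequality $\Delta(n)\ge\tau(n)/(1+\log n)$ and
the classical estimate $\sum_{n\le x}\tau(n)^t\asymp x(\log x)^{2^t-1}$. Write
$\|Y\|_t=(\EE|Y|^t)^{1/t}$. By Lemma \ref{transfer}, the upper bound will follow
from
\be\label{goal}
\|D_T\|_t\ll e^{\gamma(t)T/t}.
\ee

Let $1<t\le2$. Then $\|G_L\|_t\ll e^{\eps L}$ by Lemma \ref{square}. Lemma
\ref{decomp}, \eqref{Mt} and Minkowski's inequality give
$$
\|D_T\|_t\ll\sum_{s=0}^{T}e^{\gamma(t)s/t+\eps(T-s)}.
$$
Taking $0<\eps<\gamma(t)/t$ proves \eqref{goal}.

For $t>2$ we follow Hooley \cite{Ho}. By adding points, we may replace $D_T$ by
$D(\Pi)$, where $\Pi$ is a Poisson process of intensity 1 on $[-1,T]$. The
Fourier transform of $\phi$ is nonnegative, and is bounded away from zero on
$[-\frac12,\frac12]$. Hence
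$$
D(\Pi)\ll\int_0^1F(\zeta)\,d\zeta,\qquad
F(\zeta)=\prod_{w\in\Pi}\bigl|2\cos(\zeta e^w/2)\bigr|.
$$
Let $\zeta=e^{-s}$. For $w\le s$ bound the cosine by 1. For $w>s$ use
$|\cos(v/2)|^t\le\frac12(1+\cos v)$, noting that
$\int_s^T\cos(e^{w-s})\,dw=O(1)$ when $s\le T$. This gives
\begin{align*}
\EE F(e^{-s})^t
&=\exp\int_{-1}^T\bigl(|2\cos(e^{w-s}/2)|^t-1\bigr)\,dw\\
&\ll\exp\bigl\{(2^t-1)T-2^{t-1}\max(T-s,0)\bigr\}.
\end{align*}
Since $2^{t-1}>t$, Minkowski's inequality yields
$$
\|D(\Pi)\|_t\ll e^{(2^t-1)T/t}\int_0^\infty
e^{-s-2^{t-1}\max(T-s,0)/t}\,ds\ll e^{(2^t-1)T/t-T},
$$
which is \eqref{goal}.
\end{proof}

\end{document}
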